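\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dH}{d_{\mathrm H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cut}[1]{\lVert #1\rVert_{\square}}
\DeclareMathOperator{\val}{val}
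\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Var}{Var}

\title{Hindsight on Sparse Hypergraphs:\\[2pt] Optimal Transference and the Sparse Counting Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Keep each variable of a constraint satisfaction problem with probability $p$, solve what remains, and rescale. Bei and Wu recently found the error of this procedure for dense instances and for graphs. Their bound says nothing about sparse hypergraphs, where the question includes the theorems of Tur\'an, Ramsey and Szemer\'edi for random sets.

We bound the error on every weighted hypergraph. If the normalized degrees have bounded second moment after sampling at some rate $\tau$, then the error at rate $p$ is $O(\sqrt{\tau/p})$. This order is optimal, and the constant is polynomial in the arity and the alphabet size. The bound holds in a strong form: every assignment to the sample is matched by a single assignment to the whole instance on exponentially many objectives at once. The proof combines a fixed-point version of the comparison principle of Bei and Wu with a sampling argument from the theory of locally decodable codes.

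There are three consequences. (i)~We prove the sparse counting lemma conjectured by Gerke, Marciniszyn and Steger, the counting form of the K\L R conjecture. It holds for all graphs and uniform hypergraphs, with polynomial dependence on the exceptional proportion. (ii)~Under the usual codegree conditions, the optimum of every constraint satisfaction problem transfers to a random subset with error $\eps$ at the optimal rate $p=O(\tau/\eps^2)$. (iii)~A mean-field variational problem gives the exponential rate of the probability that the sample has an unusually cheap assignment.
\end{abstract}

\tableofcontents

\section{Introduction}

Deleting variables at random makes an optimization problem smaller. It also favors the optimizer, who can set the surviving variables knowing which constraints have disappeared. For an example, color the edges of $K_N$ red and blue so that few triangles are monochromatic. The best possible proportion is $1/4-o(1)$. Now keep each edge with probability $p$ and color afterwards. If $N^{-1}\ll p\ll N^{-1/2}$, most surviving triangles share no edge with another, and the best proportion drops to $o(1)$. If $p\gg N^{-1/2}$, it stays at $1/4-o(1)$.

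Bei and Wu~\cite{BW26} call the expected advantage of optimizing after the restriction the \emph{hindsight gain}. For $m$ bounded constraints of arity $r$ on $n$ variables over a fixed alphabet, they bound the gain per constraint by
\[
O\Bigl(\sqrt{n^{r-1}/(pm)}\Bigr).
\]
This is optimal for dense instances and for $r=2$. It is useful only when $m\gg n^{r-1}$. In the example, $r=3$, $n\asymp N^2$ and $m\asymp N^3$, so the bound exceeds one for every $p$. The same happens for arithmetic progressions of every length at least three.

In combinatorics, a statement that an optimum survives random restriction is called a \emph{transference principle}. Such principles are behind the theorems of Conlon and Gowers~\cite{CG16} and Schacht~\cite{Sch16}, and are a main use of hypergraph containers~\cite{BMS15,ST15}. This paper proves one inequality that covers the dense and sparse settings together and has the optimal error term. We then use it to prove the sparse counting lemma.

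\subsection{The Model: Constraints on a Weighted Hypergraph}\label{sec:model}

Fix integers $r\ge2$ and $k\ge1$. There are $n$ variables with labels in $[k]$. Each set $e\subseteq[n]$ with $1\le|e|\le r$ has a weight $w_e\ge0$, and not all weights vanish. An \emph{instance} $g$ consists of tables $g_e\colon[k]^e\to[-w_e,w_e]$. Its multilinear extension is
\[
f_g(x):=\sum_e\sum_{c\in[k]^e}g_e(c)\prod_{i\in e}x_{i,c_i},\qquad x\in\R^{n\times k}.
\]
We write $x_i$ for row $i$ of $x$ and $|x_i|$ for its sum.

Let $S_p$ contain each variable independently with probability $p$. The rescaled value of an assignment $\sigma\in[k]^S$ is
\[
\val^p_g(\sigma):=\sum_{e\subseteq S}p^{-|e|}g_e(\sigma_e).
\]
We follow a nonempty finite family $\cG$ of instances at once, through the set of attainable \emph{profiles}
\[
P_p(S):=\bigl\{(\val^p_g(\sigma))_{g\in\cG}:\sigma\in[k]^S\bigr\}\subseteq\R^{\cG}.
\]
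Such sets are compared in the Hausdorff distance $\dH$ of the maximum norm.

\paragraph{The sparsity parameter.}
The weights enter our bounds only through
\begin{equation}\label{eq:Lambda}
\Lambda(\tau)^2:=n\sum_{e,e'}|e\cap e'|\,w_ew_{e'}\,\tau^{1-|e\cap e'|},\qquad 0<\tau\le1.
\end{equation}
This is a normalized second moment of the degrees in $S_\tau$; see~\eqref{eq:degree}. It is nonincreasing in $\tau$. With uniform weights of total mass one, it is bounded at $\tau=1/n$ for complete hypergraphs, at $\tau=N^{-1/2}$ for the triangles of $K_N$, and at $\tau=n^{-1/(r-1)}$ for $r$-term progressions.

Whenever the model is used, we assume
\begin{equation}\label{eq:standing}
1/n\le\tau\le p\le1,\qquad |\cG|\le\ee^{\tau n},
\end{equation}
and we put
\begin{equation}\label{eq:eta}
\eta:=75\,r\,\Lambda(\tau)\sqrt{k\ln(2k)}\,\sqrt{\tau/p}.
\end{equation}

\subsection{Results: Transference with Optimal Error}

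The first theorem says that the sample and the whole instance attain nearly the same profiles.

\begin{theorem}[Transference]\label{thm:main}
The distance $X:=\dH\bigl(P_p(S_p),P_1([n])\bigr)$ satisfies
\[
\E X\le\eta,\qquad \Var X\le\frac{\Lambda(\tau)^2}{pn}.
\]
\end{theorem}

Thus every assignment to the sample has a \emph{dense model}: an assignment to all variables that has the same value, up to $X$, on every instance in $\cG$. In particular the hindsight gain of any one instance is at most $\eta$. For fixed $r$ and $k\ge2$, the factor $\sqrt{\tau/p}$ cannot be improved (Proposition~\ref{prop:sharp}). For $m$ constraints of arity $r$ and weight $1/m$, the choice $\tau=1/n$ gives $\Lambda(\tau)^2=O_r(n^r/m)$ and recovers the bound of Bei and Wu displayed above.

The second theorem concerns rare samples. Suppose that all tables are nonnegative, and regard them as costs. Given budgets $\theta=(\theta_g)_{g\in\cG}$, let $\cA(\theta)$ be the event that some $\sigma\in[k]^{S_p}$ has $\val^p_g(\sigma)\le\theta_g$ for all $g$. One way to bring this about is to treat the variables independently, keeping $i$ with label $c$ with probability $px_{i,c}$. The least entropy cost of doing so is
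\[
\Phi(\theta):=\min\Bigl\{\sum_iI_p(p|x_i|):\ x\ge0,\ |x_i|\le1\text{ for all }i,\ f_g(x)\le\theta_g\text{ for all }g\Bigr\}.
\]
Here $I_p(q):=q\ln\frac qp+(1-q)\ln\frac{1-q}{1-p}$ and $\min\emptyset=\infty$. We write $\theta\pm\eps$ for the budgets $\theta_g\pm\eps$.

\begin{theorem}[Lower tails]\label{thm:tail}
Suppose that all tables and budgets are nonnegative and that $p<1$. For every $\eps>\eta$,
\[
-\ln\Prob(\cA(\theta))\ge(1-\eta/\eps)\,\Phi(\theta+\eps).
\]
If $\eps>\eta\sqrt{|\cG|}$, then also
\[
-\ln\Prob(\cA(\theta))\le\frac{\Phi(\theta-\eps)+1}{1-|\cG|\eta^2/\eps^2}.
\]
\end{theorem}

For one label and one cost there is nothing to optimize, and this is a quantitative form of a theorem of Kozma and Samotij~\cite{KS23}.

\subsection{Applications}

Table~\ref{tab:apps} sets the consequences beside earlier work.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
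\begin{tabularx}{\textwidth}{>{\raggedright\arraybackslash}X>{\raggedright\arraybackslash}X>{\raggedright\arraybackslash}X}
\toprule
Problem & Earlier work & This paper\\
\midrule
Max-$r$CSPs under percolation & Optimal error for dense instances and graphs~\cite{BW26} & Optimal error under codegree conditions\\
Counts in subsets of random sets & Error $o(1)$~\cite{CG16,CGSS14,ABLM} & Error $O(\sqrt{\tau/p})$, polynomial in $r$\\
Sparse counting lemma & $K_3$~\cite{GMS07} and $K_4$~\cite{Vee26} & All graphs and uniform hypergraphs\\
Lower-tail rate & One edge count~\cite{KS23} & Several costs, after optimization\\
\bottomrule
\end{tabularx}
\caption{Optimality refers to the worst case over the stated class, for fixed arity and alphabet.}\label{tab:apps}
\end{table}

\paragraph{Percolation on sparse hypergraphs.}
An $r$-uniform hypergraph $\cH$ on $[n]$ with average degree $d>0$ is \emph{$(K,\tau)$-bounded} if, for each $j\in[r]$, every $j$-set lies in at most $K\tau^{j-1}d$ edges. This is the standard hypothesis of the container theorem, and it holds for progressions and for copies of a fixed hypergraph at their usual thresholds~\cite{BMS15}.

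\begin{theorem}[Percolation]\label{thm:perc}
There is an absolute constant $C$ with the following property. Let $\cH$ be $(K,\tau)$-bounded with $\tau\ge1/n$. Let $k\ge2$, $\eps\in(0,1)$, and
\[
Cr^5Kk\ln(2k)\,\tau\eps^{-2}\le p\le1.
\]
Place a table $[k]^e\to[0,1]$ on each edge $e$ of $\cH$.
\begin{enumerate}[(a)]
\item With probability at least $1-1/(100\tau n)$, the hypergraph $\cH[S_p]$ has an edge, and the maximum average values per edge on $\cH[S_p]$ and on $\cH$ differ by at most $\eps$.
\end{enumerate}
Each of the next two statements holds with probability at least $1-2\exp(-\eps^2pn/(Cr^2K))$.
\begin{enumerate}[(a),start=2]
\item If every assignment to $[n]$ has total value at least $\varphi\,e(\cH)$, then every assignment to $S_p$ has total value at least $(\varphi-\eps)p^re(\cH)$.
\item If every set of at least $\alpha n$ vertices spans at least $\varphi\,e(\cH)$ edges, then every subset of $S_p$ of size at least $(\alpha+\eps)pn$ spans at least $(\varphi-\eps)p^re(\cH)$ edges.
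\end{enumerate}
\end{theorem}

Part~(a) is a hypergraph form of Zhao's question on MaxCut under vertex percolation, which was answered for graphs in~\cite{BW26}. Large degrees alone no longer suffice when $r=3$ (Remark~\ref{rem:hadamard}). Parts~(b) and~(c) contain the Ramsey, Tur\'an and Szemer\'edi theorems for random sets~\cite{RR95,FRS10,CG16,Sch16}. Our contribution to those statements is quantitative.

\paragraph{The sparse counting lemma.}
Let $H$ be a graph on $[v]$ with $h$ edges that is not a matching. Let $m_2(H)$ be the maximum of $(e(F)-1)/(v(F)-2)$ over subgraphs $F$ with at least two edges. Take disjoint sets $V_1,\dots,V_v$ of size $N$, and put exactly $m=\rho N^2$ edges between $V_i$ and $V_j$ for each $ij\in E(H)$. Such a pair is \emph{$(\eps)$-regular} if any subsets of its two sides of size at least $\eps N$ span density $(1\pm\eps)\rho$. A \emph{canonical copy} of $H$ has its vertex $i$ in $V_i$.

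For constant $\rho$, regularity forces about $\rho^hN^v$ canonical copies. For small $\rho$ there are exceptions. Kohayakawa, \L uczak and R\"odl~\cite{KLR97} conjectured that regular graphs with \emph{no} copy are superexponentially rare, and this was proved in~\cite{BMS15,ST15}. Gerke, Marciniszyn and Steger~\cite{GMS07} conjectured the same for regular graphs that miss even a $\delta$ fraction of the expected copies; see also~\cite{GS05}. We prove their conjecture.

\begin{theorem}[Sparse counting lemma]\label{thm:count}
For every such $H$ and every $\delta\in(0,1)$ there is $A>0$ for which the following holds. Let $\beta\in(0,1/2]$ and $m\ge\beta^{-A}N^{2-1/m_2(H)}$. Of the graphs just described, at most
\[
\beta^m\binom{N^2}{m}^{h}
\]
have all pairs $(\beta^A)$-regular and contain fewer than $(1-\delta)\rho^hN^v$ canonical copies of $H$.
\end{theorem}

The conjecture asks only for some regularity parameter and some constant in the bound on $m$. Here both are polynomial in $\beta$. Theorem~\ref{thm:hyper} extends the result to uniform hypergraphs.

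\subsection{Technical Overview}

As in~\cite{BW26}, we go from $[n]$ to $S_p$ by a sequence of mild thinnings and compare consecutive instances through a gradient. The new work is in how the comparison is made and how the gradient is controlled.

\paragraph{Step 1: one model for all objectives.}
Given an assignment to the thinned instance, we seek a fractional assignment to the previous instance that matches it on all of $\cG$. Kakutani's theorem provides one that is a best response to the averaged gradient of its own worst objectives. The error is then a sum of independent terms, maximized over a convex hull of gradients.

\paragraph{Step 2: a second sample.}
Vector contraction reduces this maximum to the Rademacher width of the gradients. Bei and Wu bound the corresponding quantity by relaxing products of variables to arbitrary tensors, which discards sparsity. We instead sample the variables again, at rate $\tau$. A gradient is the average of its sampled versions, so sampling can only increase the width. Only $\exp(O(\tau n))$ assignments remain, and a union bound suffices. The sampled gradient has to be unbiased, but it need not be accurate. This is why no logarithm is lost.

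\paragraph{Step 3: iteration and entropy.}
The step at rate $t$ costs $O(\sqrt{\tau/t})$, and these costs form a geometric series. Thinning by a factor $1+1/r$ keeps the constants polynomial in $r$. For lower tails we carry an entropy term through the same argument. Harris's inequality shows that favoring cheap samples does not increase the expected width.

\paragraph{Applications.}
For the counting lemma, suppose that there are too many exceptional graphs. A random one then has small relative entropy, so most of it can be placed inside a binomial random graph that is denser by a constant factor. Theorem~\ref{thm:main} gives that part a dense model, in which the copies can be counted directly.

\subsection{Related Work}

\paragraph{Sampling dense instances.}
Alon, Fernandez de la Vega, Kannan and Karpinski~\cite{AFKK03} showed that $\tilde O(\eps^{-4})$ variables preserve a dense optimum, and Bei and Wu~\cite{BW26} obtained the optimal $O(\eps^{-2})$. A bound polynomial in the arity and polylogarithmic in the alphabet size, with a larger power of $1/\eps$, appears in~\cite{BCCFM26}. The comparison of two optima through one direction, its combination with vector contraction, and iterated thinning are all taken from~\cite{BW26}.

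\paragraph{Transference and counting.}
Conlon and Gowers~\cite{CG16} construct dense models at the correct threshold for progressions and for strictly balanced hypergraphs. Conlon, Gowers, Samotij and Schacht~\cite{CGSS14} prove counting lemmas for regular subgraphs of a typical random graph, with asymptotically exact counts in the strictly balanced case. These do not include the bound $\beta^m$ on the proportion of exceptions. Allen, B\"ottcher, Lada and Mergoni Cecchelli~\cite{ABLM} give a general qualitative transference principle with counting. Containers with polynomial dependence on the uniformity are due to Balogh and Samotij~\cite{BS20}. The counting conjecture was proved in~\cite{GMS07} for $K_\ell$ when $m\ge CN^{2-1/(\ell-1)}$, which is the conjectured range for triangles. Veeranonchai~\cite{Vee26} treated $K_4$. We know of no earlier proof of the general case.

\paragraph{Gradient width.}
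Chatterjee and Dembo~\cite{CD16} related mean-field behavior to the size of the set of gradients, and Eldan~\cite{Eld18} measured that size by Gaussian width. The exponential estimate in Lemma~\ref{lem:fluct} is a version of an inequality of Augeri~\cite{Aug21}. Harris's inequality plays a similar role to ours in~\cite{KS23}. Step~2 adapts the sampling argument of Katz and Trevisan~\cite{KT00} for locally decodable codes. The connection between such codes and the width of polynomial images of the cube is discussed in~\cite{BG20}.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects notation and standard tools. Section~\ref{sec:step} develops the estimates for one thinning, and Section~\ref{sec:iterate} proves Theorems~\ref{thm:main} and~\ref{thm:tail}. Sections~\ref{sec:perc} and~\ref{sec:count} contain the two applications.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Standard inequalities.}
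The symbols $\omega_i$ and $\omega_{i,c}$ denote independent uniform signs. We use the following facts from~\cite{BLM13}.
\begin{itemize}
\item If $X_1,\dots,X_M$ satisfy $\E\ee^{uX_j}\le\ee^{u^2V/2}$ for all real $u$, then $\E\max_jX_j\le\sqrt{2V\ln M}$. A centered function of independent variables satisfies this hypothesis with $V=\sum_ib_i^2$ if changing variable $i$ changes it by at most $2b_i$. We call this the \emph{maximal inequality}.
\item (Efron--Stein) $\Var F(S_p)\le p(1-p)\sum_i\E\bigl(F(S_p\cup\{i\})-F(S_p\setminus\{i\})\bigr)^2$.
\item (Harris) A nondecreasing and a nonincreasing function of $S_p$ have nonpositive covariance.
\end{itemize}
We also use Maurer's vector-contraction inequality~\cite{Mau16}. Let $\cV\subseteq\R^{n\times k}$ be nonempty and compact, and suppose that $|\phi_i(v_i)-\phi_i(v_i')|\le L_i\|v_i-v_i'\|_2$ for all $v,v'\in\cV$. Then
\begin{equation}\label{eq:maurer}
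\E\max_{v\in\cV}\sum_i\omega_i\phi_i(v_i)\le\sqrt2\,\E\max_{v\in\cV}\sum_{i,c}\omega_{i,c}L_iv_{i,c}.
\end{equation}

\paragraph{Entropy.}
For $s\in(0,1]$ put $\psi_s(u):=\ln(1-s+s\ee^u)$. With the convention that $I_1(1)=0$ and $I_1(q)=\infty$ for $q<1$, we have
\begin{equation}\label{eq:dual}
\psi_s(u)=\max_{q\in[0,1]}\bigl(qu-I_s(q)\bigr),\qquad \psi_{ss'}=\psi_s\circ\psi_{s'}.
\end{equation}
The maximum is attained at $q=\psi_s'(u)$, which lies in $[0,s]$ when $u\le0$. If $\xi$ is any random element of $\{0,1\}^n$ and $q_i:=\Prob(\xi_i=1\mid\xi_1,\dots,\xi_{i-1})$, then the relative entropy of its law with respect to independent Bernoulli$(s)$ bits is $\sum_i\E I_s(q_i)$. This is the \emph{chain rule}.

\paragraph{Degrees.}
For $a\in\R^n_{\ge0}$ let $D_i(a):=\sum_{e\ni i}w_e\prod_{j\in e\setminus\{i\}}a_j$, which does not depend on $a_i$. Write $\zeta^t:=\one_{S_t}/t$. Expanding the square gives
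\begin{equation}\label{eq:degree}
\sum_i\E D_i(\zeta^t)^2=\frac{\Lambda(t)^2}{n}.
\end{equation}

\paragraph{Fractional assignments.}
Define
\[
Z_a:=\{x\ge0:|x_i|=a_i\text{ for all }i\},\qquad B_a:=\{x\ge0:|x_i|\le a_i\text{ for all }i\},
\]
and let $Q(a):=\{(f_g(x))_{g\in\cG}:x\in Z_a\}$. The vertices of $Z_{\one_S/t}$ correspond to assignments on $S$, so $P_t(S)\subseteq Q(\one_S/t)$. Each $f_g$ is affine in each row, and
\begin{equation}\label{eq:gradient}
|\partial_{i,c}f_g(x)|\le D_i(a)\qquad(x\in B_a).
\end{equation}

\begin{lemma}[Rounding]\label{lem:round}
For $t\in[p,1]$ we have $\E\,\dH\bigl(P_t(S_t),Q(\zeta^t)\bigr)\le\eta/50$.
\end{lemma}

\begin{proof}
Fix $S_t$, put $a=\zeta^t$, and let $x\in Z_a$. Give each $i\in S_t$ an independent label with distribution $x_i/a_i$. The rescaled value of $g$ then has mean $f_g(x)$, and relabeling $i$ changes it by at most $2a_iD_i(a)$. By the maximal inequality, some labeling has a profile within
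\[
\Bigl(2\ln(2|\cG|)\sum_ia_i^2D_i(a)^2\Bigr)^{1/2}
\]
of that of $x$. Now $\ln(2|\cG|)\le2\tau n$. The sum has mean $\Lambda(t)^2/(tn)$, by~\eqref{eq:degree} and the independence of $a_i$ and $D_i(a)$. The expected distance is therefore at most $2\Lambda(\tau)\sqrt{\tau/p}\le\eta/50$.
\end{proof}

\section{One Thinning Step}\label{sec:step}

This section prepares the comparison of two consecutive instances. Let $\cG^\pm$ consist of the instances in $\cG$, their negatives, and the zero instance. Define the hull of gradients and its width by
\[
\cV(a):=\conv\{\nabla f_g(x):g\in\cG^\pm,\ x\in B_a\},\qquad
R(a):=\E_\omega\max_{v\in\cV(a)}\sum_{i,c}\omega_{i,c}\,a_iv_{i,c}.
\]
The set $\cV(a)$ is compact and contains $0$. For fixed $b>0$, the function $U\mapsto R(b\one_U)$ is nondecreasing. Indeed, enlarging $U$ enlarges the hull and adds independent terms of mean zero, which cannot lower an expected maximum.

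\subsection{A Simultaneous Comparison Principle}

The next lemma extends the comparison principle of~\cite{BW26} to several objectives and a convex penalty.

\begin{lemma}[Simultaneous comparison]\label{lem:compare}
Let $f_1,\dots,f_M$ be polynomials on a Euclidean space, let $\theta\in\R^M$, and put $\Gamma:=\max_j(f_j-\theta_j)$. Let $J$ be a continuous convex function on a nonempty compact convex set $Z$, and let $y$ be any point of the space. There are $z\in Z$ and
\[
v\in\conv\{\nabla f_j(x):j\in[M],\ x\text{ on the segment from }y\text{ to }z\}
\]
such that $z$ minimizes $\ip v\cdot+J$ on $Z$ and $\Gamma(z)-\Gamma(y)\le\ip v{z-y}$.
\end{lemma}

\begin{proof}
For $z\in Z$ and a probability vector $\mu$ on $[M]$, put
\[
v(z,\mu):=\sum_j\mu_j\int_0^1\nabla f_j\bigl(y+u(z-y)\bigr)\,du.
\]
Map $(z,\mu)$ to the set of pairs $(z',\mu')$ in which $z'$ minimizes $\ip{v(z,\mu)}\cdot+J$ on $Z$ and the probability vector $\mu'$ maximizes $\sum_j\mu'_j(f_j(z)-\theta_j)$. This correspondence acts on a compact convex set, has nonempty convex values, and has a closed graph. By Kakutani's theorem it has a fixed point $(z,\mu)$. There $\Gamma(z)=\sum_j\mu_j(f_j(z)-\theta_j)$, while $\Gamma(y)\ge\sum_j\mu_j(f_j(y)-\theta_j)$. Hence
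\[
\Gamma(z)-\Gamma(y)\le\sum_j\mu_j\bigl(f_j(z)-f_j(y)\bigr)=\ip{v(z,\mu)}{z-y}.\qedhere
\]
\end{proof}

\subsection{Fluctuations}

The direction $v$ will depend on the thinning, so we need bounds that are uniform in $v$.

\begin{lemma}[Fluctuation bound]\label{lem:fluct}
Let $\cV\subseteq\cV(a)$ be nonempty and compact, and let $\lambda>0$. Suppose that $|\phi_i(v_i)-\phi_i(v_i')|\le\lambda a_i\|v_i-v_i'\|_2$ for all $v,v'\in\cV$. Let $\xi_1,\dots,\xi_n$ be independent Bernoulli$(s)$ bits with $0<s<1$. Then, for either choice of sign,
\begin{align}
\E\max_{v\in\cV}\ \pm\sum_i(\xi_i-s)\phi_i(v_i)&\le\sqrt2\,\lambda R(a),\label{eq:mean}\\
\ln\E\exp\max_{v\in\cV}\sum_i\Bigl(\xi_i\phi_i(v_i)-\psi_s\bigl(\phi_i(v_i)\bigr)\Bigr)&\le\sqrt2\,\lambda R(a).\label{eq:exp}
\end{align}
\end{lemma}

\begin{proof}
The function $G(u):=\max_{v\in\cV}\sum_iu_i\phi_i(v_i)$ is convex. We claim that every martingale difference sequence $X=(X_i)$ with values in $[-1,1]$ satisfies
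\begin{equation}\label{eq:convex}
\E G(X)\le\E G(\omega)\le\sqrt2\,\lambda R(a).
\end{equation}
Replace $X_n,X_{n-1},\dots,X_1$ in turn by independent signs. When $X_i$ is replaced, condition on the earlier $X_j$ and the later signs. As a function of coordinate $i$, $G$ lies below its chord on $[-1,1]$, and $X_i$ has conditional mean zero. So the replacement does not decrease the expectation. The second inequality in~\eqref{eq:convex} follows from~\eqref{eq:maurer}. Taking $X_i=\pm(\xi_i-s)$ proves~\eqref{eq:mean}.

Let $F(\xi)$ be the maximum in~\eqref{eq:exp}. Let $\nu$ be the law whose density with respect to the law of $\xi$ is proportional to $\ee^F$, and let $q_i$ be its conditional probabilities. The relative entropy of $\nu$ is $\E_\nu F-\ln\E\ee^F$, so the chain rule gives
\[
\ln\E\ee^F=\E_\nu\Bigl[F(\xi)-\sum_iI_s(q_i)\Bigr].
\]
By~\eqref{eq:dual}, $\psi_s(u)+I_s(q_i)\ge q_iu$ for every $u$. The right side is therefore at most $\E_\nu G(\xi-q)$. Under $\nu$, the sequence $\xi_i-q_i$ consists of martingale differences in $[-1,1]$, and~\eqref{eq:convex} applies.
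\end{proof}

\subsection{The Width of the Gradients}

We now bring in the sparsity of the hypergraph.

\begin{lemma}[Width bound]\label{lem:width}
For $t\in[\tau,1]$ and $\alpha\ge1$,
\[
\E R(\alpha\zeta^t)\le3\alpha^r\Lambda(\tau)\sqrt{k\ln(2k)}\,\sqrt{\tau/t}.
\]
\end{lemma}

\begin{proof}
Fix $S_t$ and put $a=\alpha\zeta^t$. Let $T$ keep each element of $S_t$ independently with probability $\tau/t$, independently of the signs, and put $b=\alpha\one_T/\tau$. For $x\in B_a$, define $x^T\in B_b$ by $x^T_j:=(t/\tau)\one[j\in T]\,x_j$. The rows of $x^T$ are independent with means $x_j$, and every partial derivative of $f_g$ is affine in each row. Thus $\E_T\nabla f_g(x^T)=\nabla f_g(x)$. Moving this expectation outside the maximum gives
\[
R(a)\le\E_T\E_\omega\max_{g\in\cG^\pm}\ \max_{x\in B_b}\ \sum_{i,c}\omega_{i,c}\,a_i\,\partial_{i,c}f_g(x).
\]
The sum is affine in each row of $x$, so it is maximized at one of the $(k+1)^{|T|}$ vertices of $B_b$. By~\eqref{eq:gradient}, the squares of the coefficients of the signs sum to at most
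\[
V:=k\alpha^{2r}\sum_i(\zeta^t_i)^2D_i(\one_T/\tau)^2.
\]
The maximal inequality bounds the inner expectation by $\sqrt{2VL}$, where $L:=|T|\ln(k+1)+\ln|\cG^\pm|$.

Now average over $S_t$ as well. The set $T$ has the law of $S_\tau$, and $D_i(\one_T/\tau)$ is independent of $\zeta_i^t$. By~\eqref{eq:degree} and~\eqref{eq:standing},
\[
\E V=\frac{k\alpha^{2r}\Lambda(\tau)^2}{tn},\qquad
\E L\le\tau n\ln(2k)+\tau n+\ln3\le\tfrac92\,\tau n\ln(2k).
\]
The inequality $\E\sqrt{2VL}\le\sqrt{2\,\E V\,\E L}$ finishes the proof.
\end{proof}

\section{Transference}\label{sec:iterate}

We apply these estimates along a geometric sequence of rates. Put $t_0=p$ and $t_j=\min\{1,(1+1/r)t_{j-1}\}$, stopping at the first index $j_*$ with $t_{j_*}=1$. The ratios $\alpha_j:=t_j/t_{j-1}$ satisfy $\alpha_j^r\le\ee$. Also
\[
\sum_{j=1}^{j_*}t_j^{-1/2}\le\frac{p^{-1/2}}{1-\sqrt{r/(r+1)}}\le2(r+1)p^{-1/2}\le3rp^{-1/2}.
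\]
Since $9\ee<25$, Lemma~\ref{lem:width} gives
\begin{equation}\label{eq:total}
\sum_{j=1}^{j_*}\E R(\alpha_j\zeta^{t_j})\le\eta/3.
\end{equation}
Couple the sets $S_{t_0}\subseteq\dots\subseteq S_{t_{j_*}}=[n]$ by successive independent thinnings. When discussing step $j$, we write $t=t_j$, $\alpha=\alpha_j$ and $s=1/\alpha$. Given $S_t=U$, the smaller set $S_{st}$ is $U_\xi:=\{i\in U:\xi_i=1\}$, where the $\xi_i$ are independent Bernoulli$(s)$ bits.

\subsection{Iterated Thinning}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{One step.} Condition on $S_t$, and put $a=\zeta^t$ and $b=\zeta^{st}$. Then $b_i-a_i=\alpha a_i(\xi_i-s)$, and both $Z_a$ and $Z_b$ lie in the convex set $B_{\alpha a}$.

Given $y\in Z_b$, apply Lemma~\ref{lem:compare} to the polynomials $f_g$ for $g\in\cG^\pm$, with $\theta_g=f_g(y)$, $Z=Z_a$ and $J=0$. We obtain $z\in Z_a$ and $v\in\cV(\alpha a)$ such that
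\[
\max_{g\in\cG}|f_g(z)-f_g(y)|\le\ip vz-\ip vy\le\sum_i(a_i-b_i)\min_cv_{i,c}.
\]
The last inequality holds because $z$ minimizes $\ip v\cdot$ on $Z_a$ and $y\in Z_b$. The same argument applies with $a$ and $b$ exchanged. Hence
\[
\dH\bigl(Q(a),Q(b)\bigr)\le\max_{v\in\cV(\alpha a)}\Bigl|\sum_i(\xi_i-s)\,\alpha a_i\min_cv_{i,c}\Bigr|.
\]
Since $0\in\cV(\alpha a)$, this is at most the sum of the two one-sided maxima. The minimum of the coordinates is a $1$-Lipschitz function, so~\eqref{eq:mean} bounds the conditional expectation by $2\sqrt2\,R(\alpha a)$.

\emph{The mean.} Sum over the steps using~\eqref{eq:total}, and apply Lemma~\ref{lem:round} at $t=p$ and at $t=1$. This gives
\[
\E X\le\frac{2\sqrt2}3\,\eta+\frac{2}{50}\,\eta\le\eta.
\]

\emph{The variance.} Restricting or extending an assignment at $i$ changes each rescaled value by at most $D_i(\zeta^p)/p$. Changing whether $i$ belongs to $S_p$ therefore changes $X$ by at most this amount. The Efron--Stein inequality and~\eqref{eq:degree} give $\Var X\le\Lambda(p)^2/(pn)\le\Lambda(\tau)^2/(pn)$.
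\end{proof}

\subsection{Lower Tails}

For Theorem~\ref{thm:tail} we interpolate between the event and the variational problem. At rate $t$ the set $S_t$ is random, while the remaining thinning down to rate $p$ is chosen by the optimizer at an entropy cost.

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
The value $\Phi(\theta+\eps)$ is finite, since $x=0$ is feasible. For the first inequality we may assume that it is positive. Put $\lambda:=\Phi(\theta+\eps)/\eps$ and
\[
\Gamma(x):=\max\Bigl\{0,\ \max_{g\in\cG}\bigl(f_g(x)-\theta_g\bigr)\Bigr\}.
\]

\emph{Interpolation.} For $t\in[p,1]$ and $U\subseteq[n]$, define
\[
J_{t,U}(x):=\sum_{i\in U}I_{p/t}(p|x_i|),\qquad
F_t(U):=\min_{x\in B_{\one_U/t}}\bigl(\lambda\Gamma(x)+J_{t,U}(x)\bigr).
\]
The function $F_t$ is finite and nonnegative. It is nondecreasing in $U$: because the tables are nonnegative, removing $i$ from $U$ and setting $x_i=0$ increases neither term. On $\cA(\theta)$ we have $F_p(S_p)=0$. At the other end, each $x\in B_{\one}$ either has $\Gamma(x)>\eps$ or is feasible for $\Phi(\theta+\eps)$. Thus
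\begin{equation}\label{eq:ends}
\Prob(\cA(\theta))\le\E\ee^{-F_p(S_p)},\qquad F_1([n])\ge\lambda\eps.
\end{equation}

\emph{One step.} Fix $U$ and $\xi$, and put $a=\one_U/t$ and $\pi=p/(st)$. Let $y$ attain $F_{st}(U_\xi)$. Apply Lemma~\ref{lem:compare} to $\Gamma$ with $Z=B_a$ and $J=J_{t,U}/\lambda$, which is continuous because $p/t<1$. The resulting direction $v$ lies in
\[
\cV:=\{v\in\cV(\alpha a):v\ge0\}.
\]
Put $\ell_i:=(\lambda/p)\min_cv_{i,c}\ge0$. We minimize row by row using~\eqref{eq:dual}, whose maximizer lies in the allowed range because $-\ell_i\le0$. This gives
\begin{align*}
\lambda\ip vz+J_{t,U}(z)&=-\sum_{i\in U}\psi_{s\pi}(-\ell_i),\\
\lambda\ip vy+J_{st,U_\xi}(y)&\ge-\sum_{i\in U}\xi_i\psi_\pi(-\ell_i).
\end{align*}
Let $\phi_i(v_i):=\psi_\pi(-\ell_i)$ for $i\in U$, and let $\phi_i:=0$ otherwise. We have $\Gamma(z)-\Gamma(y)\le\ip v{z-y}$ and $\psi_{s\pi}=\psi_s\circ\psi_\pi$. Consequently
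\[
F_t(U)-F_{st}(U_\xi)\le\max_{v\in\cV}\sum_i\Bigl(\xi_i\phi_i(v_i)-\psi_s\bigl(\phi_i(v_i)\bigr)\Bigr).
\]
On the negative half-line, $0\le\psi_\pi'\le\pi$. So for $i\in U$, the function $\phi_i$ has Lipschitz constant $\pi\lambda/p=\lambda\alpha a_i$ on nonnegative rows. Writing $M(U):=\E_\xi\ee^{-F_{st}(U_\xi)}$, we obtain from~\eqref{eq:exp} that
\begin{equation}\label{eq:tailstep}
\ee^{-F_t(U)}\ge M(U)\exp\bigl(-\sqrt2\,\lambda R(\alpha\one_U/t)\bigr).
\end{equation}

\emph{Averaging.} Take $U=S_t$, and abbreviate $M=M(S_t)$ and $R=R(\alpha\zeta^t)$. The first is a nonincreasing function of $S_t$ and the second is nondecreasing. Harris's inequality gives $\E[MR]\le\E M\,\E R$. By~\eqref{eq:tailstep} and Jensen's inequality for the law with density $M/\E M$,
\[
\E\ee^{-F_t(S_t)}\ge\E M\cdot\exp\Bigl(-\sqrt2\,\lambda\frac{\E[MR]}{\E M}\Bigr)
\ge\E\ee^{-F_{st}(S_{st})}\cdot\ee^{-\sqrt2\,\lambda\E R}.
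\]
Multiply over the steps. By~\eqref{eq:total} and~\eqref{eq:ends}, $\ln\Prob(\cA(\theta))\le-\lambda\eps+\lambda\eta$. This is the first inequality.

\emph{The reverse inequality.} We may assume that some $x$ attains $\Phi(\theta-\eps)$. Independently for each $i$, keep $i$ with label $c$ with probability $px_{i,c}$, and discard it with the remaining probability. Let $\nu$ be the law of the kept set. The rescaled value of $g$ has mean $f_g(x)\le\theta_g-\eps$. Its variance is at most
\[
\sum_{e\cap e'\ne\emptyset}w_ew_{e'}p^{-|e\cap e'|}\le\frac{\Lambda(p)^2}{pn}\le\eta^2.
\]
Chebyshev's inequality gives $\nu(\cA(\theta))\ge1-|\cG|\eta^2/\eps^2$. The relative entropy of $\nu$ with respect to the law of $S_p$ is $\Phi(\theta-\eps)$. By data processing it is at least $-\nu(\cA(\theta))\ln\Prob(\cA(\theta))-\ln2$, and the claim follows.
\end{proof}

In particular, budgets that are well out of reach for the whole instance are met by the sample with exponentially small probability.

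\begin{corollary}[Exponential failure probability]\label{cor:exp}
Suppose that all tables are nonnegative, that $\eps\ge2\eta$, and that no $\sigma\in[k]^n$ has $\val_g^1(\sigma)\le\theta_g+3\eps$ for all $g$. Then
\[
\Prob(\cA(\theta))\le\exp\Bigl(-\frac{\eps^2pn}{4\Lambda(\tau)^2}\Bigr).
\]
\end{corollary}

\begin{proof}
The event is impossible if $p=1$ or if a budget is negative, so assume otherwise. Let $x$ be feasible for $\Phi(\theta+\eps)$, and increase its entries to reach a point of $Z_{\one}$. By~\eqref{eq:gradient}, each cost grows by at most $\sum_i(1-|x_i|)D_i(\one)$. Rounding by Lemma~\ref{lem:round} adds at most $\eps$. The hypothesis therefore forces this sum to be at least $\eps$.

For $u\in[0,1]$ we have $I_p(pu)\ge p(1-u)^2/2$, since $I_p''\ge1/p$ on $(0,p]$. Cauchy--Schwarz and~\eqref{eq:degree} now give $\Phi(\theta+\eps)\ge\eps^2pn/(2\Lambda(1)^2)$. Apply Theorem~\ref{thm:tail} and use $\Lambda(1)\le\Lambda(\tau)$.
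\end{proof}

\subsection{Sharpness}

Disjoint copies of the extremal example of~\cite{BW26} show that the error has the right order at every level of sparsity.

\begin{proposition}[Sharpness]\label{prop:sharp}
Let $\tau=1/m$ with $m$ even, and let $n$ be a multiple of $rm$. There is an $r$-uniform instance with two labels, total weight one and $\Lambda(\tau)^2\le r^22^{r-1}$ whose hindsight gain is at least $\frac17\sqrt{\tau/p}$ for all $p\in[\tau,1/2]$.
\end{proposition}

\begin{proof}
Split the variables into $b$ blocks, each made of groups $G_1,\dots,G_r$ of size $m$. Fix signs $s_i$ on each $G_2$ with sum zero. Every transversal $(i_1,\dots,i_r)$ of a block has weight $w=1/(bm^r)$, and pays $w$ exactly when the label of $i_1$, taken from $\{\pm1\}$, equals $s_{i_2}$. Every assignment has value $1/2$. Since $\E(|G_j\cap S_\tau|/\tau)^2\le2m^2$, equation~\eqref{eq:degree} gives $\Lambda(\tau)^2\le n^2w^2(2m^2)^{r-1}=r^22^{r-1}$.

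In the sample, label $G_1$ by the sign of $W:=\sum_{i\in G_2\cap S_p}s_i$. The expected rescaled value is $1/2+\E|W|/(2pm)$. With $V:=mp(1-p)\ge1/2$, we have $\E W^2=V$ and $\E W^4\le V+3V^2\le5V^2$. H\"older's inequality yields $\E|W|\ge\sqrt{V/5}\ge\sqrt{mp/10}$, which proves the claim.
\end{proof}

The hypergraph in this example is $(1,\tau)$-bounded, so the factor $\eps^{-2}$ in Theorem~\ref{thm:perc} is also optimal.

\begin{remark}[Large degrees are not enough]\label{rem:hadamard}
Take Boolean variables $u_x,v_x$ for $x\in\mathbb F_2^d$, and $c_j,c_j'$ for $j\in[d]$. Let $\mathbf e_j$ be the $j$th basis vector. The triple $\{c_j,u_x,v_{x+\mathbf e_j}\}$ asks that its last two variables agree, and $\{c_j',u_x,v_{x+\mathbf e_j}\}$ asks that they differ. All degrees are at least $2d$, and no pair lies in more than two triples. Every assignment satisfies half of the constraints.

Sample with $p=1/2$. Let $\chi$ be the linear function with $\chi(\mathbf e_j)=0$ exactly when $c_j$ survives, and give $u_x$ and $v_x$ the label $\chi(x)$. Whenever $c_j$ or $c_j'$ survives, one surviving member of this pair has all its constraints satisfied. The expected rescaled fraction of satisfied constraints is thus $3/4$ for every $d$.
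\end{remark}

\section{Application I: Percolation on Sparse Hypergraphs}\label{sec:perc}

To deduce Theorem~\ref{thm:perc}, we convert the codegree conditions into a bound on $\Lambda$. Using the rate $r\tau$ in place of $\tau$ avoids a factor exponential in $r$.

\begin{proof}[Proof of Theorem~\ref{thm:perc}]
Give each edge weight $1/e(\cH)$ and each singleton weight $1/n$. For a fixed edge $e$,
\[
\sum_{e'\in\cH}|e\cap e'|(r\tau)^{1-|e\cap e'|}\le Kd\sum_{j=1}^rj\binom rjr^{1-j}=Kdr(1+1/r)^{r-1}\le\ee Kdr.
\]
As $nd=r\,e(\cH)$, the edges alone give $\Lambda(r\tau)^2\le\ee Kr^2$. The singletons alone give $\Lambda=1$. By~\eqref{eq:degree} and Minkowski's inequality, $\Lambda$ is subadditive in the weights. Since $K\ge1$, it follows that $\Lambda(r\tau)\le3r\sqrt K$.

We use the model with parameter $r\tau$ and at most two instances. For large $C$, condition~\eqref{eq:standing} holds and $\eta\le\eps/12$. Let $g$ consist of the given tables divided by $e(\cH)$.

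(a) Let $\cG$ consist of $g$ and the instance that pays $1/e(\cH)$ on every edge. Theorem~\ref{thm:main} and Chebyshev's inequality give
\[
\Prob(X>\eps/4)\le\frac{324\,r^2K}{\eps^2pn}\le\frac1{100\tau n}.
\]
If $X\le\eps/4$, the rescaled optimum is within $\eps/4$ of the true one, which lies in $[0,1]$. The rescaled edge count is within $\eps/4$ of $1$. Their ratio is then within $(\eps/2)/(3/4)\le\eps$ of the true optimum.

(b) Apply Corollary~\ref{cor:exp} to $g$ with budget $\varphi-\eps$ and accuracy $\eps/6$.

(c) Use two labels, ``chosen'' and ``not chosen''. One cost charges $1/e(\cH)$ for each edge whose vertices are all chosen, and has budget $\varphi-\eps$. The other charges $1/n$ for each vertex not chosen, and has budget $1-\alpha-\eps/2$. By hypothesis, no assignment to $[n]$ meets both budgets after they are raised by $\eps/2$. So Corollary~\ref{cor:exp} applies with accuracy $\eps/6$. A subset violating~(c) meets both budgets unless $|S_p|>(1+\eps/2)pn$. By Chernoff's bound, the latter event has probability at most $\ee^{-\eps^2pn/12}$.
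\end{proof}

\section{Application II: The Sparse Counting Lemma}\label{sec:count}

We prove the counting lemma directly for hypergraphs. Let $H$ be an $\ell$-uniform hypergraph on $[v]$ with $h\ge2$ edges. Isolated vertices only multiply all counts by powers of $N$, so we assume there are none. Let $a$ be the largest size of the intersection of two distinct edges. We assume $a\ge1$, since for matchings the count below is always exact. Put
\[
m_\ell(H):=\max_{F\subseteq H,\ e(F)\ge2}\frac{e(F)-1}{v(F)-\ell},
\]
where $v(F)$ counts the vertices covered by the edges of $F$. Two edges sharing $a$ vertices show that
\begin{equation}\label{eq:ma}
\ell-1/m_\ell(H)\ge a.
\end{equation}

Let $V_1,\dots,V_v$ be disjoint sets of size $N$, and put $V_e:=\prod_{j\in e}V_j$. A \emph{system} $Y$ consists of a set $Y_e\subseteq V_e$ for each $e\in E(H)$. A \emph{copy} in $Y$ is a point $x\in\prod_jV_j$ with $x_e\in Y_e$ for all $e$. A \emph{box} in $V_e$ is an intersection of sets, each of which depends on only $a$ coordinates. For $U\colon V_e\to\R$, let $\cut U$ be the maximum of $|\E[U\one_C]|$ over boxes $C$, where the expectation is uniform on $V_e$.

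\begin{theorem}[Counting lemma for hypergraphs]\label{thm:hyper}
For every such $H$ and every $\delta\in(0,1)$ there is $A>0$ for which the following holds. Let $\beta\in(0,1/2]$ and $m=\rho N^\ell\ge\beta^{-A}N^{\ell-1/m_\ell(H)}$. At most $\beta^m\binom{N^\ell}m^h$ systems $Y$ satisfy
\[
|Y_e|=m,\qquad\cut{\one_{Y_e}/\rho-1}\le\beta^A\qquad\text{for all }e\in E(H)
\]
and contain fewer than $(1-\delta)\rho^hN^v$ copies.
\end{theorem}

For graphs, the boxes are the rectangles $C_1\times C_2$. An $(\eps)$-regular pair with $\eps\le1/2$ has $\cut{\one_{Y_e}/\rho-1}\le2\eps$. This is immediate for rectangles with both sides of size at least $\eps N$. If $|C_1|<\eps N$, then regularity applied to the complement of $C_1$ shows that at most $(1-(1-\eps)^2)m\le2\eps m$ edges meet $C_1$, which gives the bound again. So Theorem~\ref{thm:hyper} implies Theorem~\ref{thm:count}, with $A$ increased by one.

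\subsection{Covering by a Binomial Set}

A random set of small relative entropy fits mostly inside a somewhat denser binomial set. The idea is close to one round of the spread lemma~\cite{ALWZ21,FKNP21}.

\begin{lemma}[Covering]\label{lem:cover}
Let $Y\subseteq[n]$ be a random set whose law has relative entropy $D$ with respect to that of $S_\rho$, where $0<\rho<1$. Let $\kappa>\ee$ and $p=\min\{1,\kappa\rho\}$. There is a coupling of $Y$ and $S_p$ with $\E|Y\setminus S_p|\le D/(\ln\kappa-1)$.
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_n$ be independent and uniform in $[0,1]$. Generate $Y$ in order, including $i$ when $u_i\le q_i$, where $q_i$ is its conditional probability given the earlier decisions. Put $S_p=\{i:u_i\le p\}$. Then $\E|Y\setminus S_p|=\sum_i\E(q_i-p)_+$. If $p<q\le1$, then $q>\kappa\rho$, and
\[
I_\rho(q)\ge q\ln(q/\rho)-q+\rho\ge q(\ln\kappa-1).
\]
Hence $(q_i-p)_+\le I_\rho(q_i)/(\ln\kappa-1)$ in all cases. Sum over $i$ and use the chain rule.
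\end{proof}

\subsection{Counting in the Dense Model}

The model will be bounded by $\kappa$, but the mass lost in the covering is of order $1/\ln\kappa$. This is too large for the usual counting lemma, whose error grows as a power of $\kappa$. The next lemma allows a loss that does not depend on $\kappa$.

\begin{lemma}[Dense counting with lost mass]\label{lem:dense}
For every $\delta\in(0,1)$ there is $\gamma=\gamma(h,\delta)\in(0,1)$ such that the following holds for all $\kappa\ge1$. Suppose that $W_e,U_e\colon V_e\to\R$ satisfy
\[
0\le W_e\le\min\{\kappa,U_e\},\qquad\cut{U_e-1}\le\gamma\kappa^{-2h},\qquad\E W_e\ge1-2\gamma
\]
for every $e\in E(H)$. Then $\E\prod_eW_e(x_e)\ge1-\delta/2$.
\end{lemma}

\begin{proof}
A \emph{pattern} is an $\ell$-uniform hypergraph $F$ in which distinct edges share at most $a$ vertices, together with a homomorphism to $H$. Give each vertex of $F$ an independent uniform value in the class of its image. Let $\Pi_F$ be the product, over the edges of $F$, of the corresponding functions $W_e$.

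Suppose that $e(F)\le2h$ and that adding a new edge $f$, with image $e$, gives another pattern. Fix all values outside $f$. Then $\kappa^{-e(F)}\Pi_F$ is a product of $[0,1]$-valued functions, each depending on at most $a$ coordinates of $x_f$. It is therefore an average of indicators of boxes, and
\begin{equation}\label{eq:replace}
\bigl|\E[(U_e(x_f)-1)\Pi_F]\bigr|\le\gamma.
\end{equation}
Since $W_e\le U_e$, adding edges one at a time shows that
\begin{equation}\label{eq:upper}
\E\Pi_F\le1+2h\gamma\qquad\text{whenever }e(F)\le2h.
\end{equation}

List the edges of $H$ as $e_1,\dots,e_h$, and let $T_j:=\E\prod_{i\le j}W_{e_i}(x_{e_i})$, with $T_0=1$. Fix $j$, and write $W=W_{e_j}$ and $U=U_{e_j}$. Let $G$ be the conditional expectation of $\prod_{i<j}W_{e_i}(x_{e_i})$ given $x_{e_j}$, so that $\E G=T_{j-1}$ and $\E[WG]=T_j$.

The square $G^2$ corresponds to two copies of the first $j-1$ edges glued along the vertices of $e_j$. This is a pattern, and it remains one when $e_j$ is added. By~\eqref{eq:upper}, $\E(1-G)^2\le2(1-T_{j-1})+2h\gamma$. Applying~\eqref{eq:replace} to $1$, $G$ and $G^2$, we get
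\[
\E[U(1-G)^2]\le2(1-T_{j-1})+(2h+4)\gamma.
\]
Now $0\le W\le U$ and $\E U\le2$, so Cauchy--Schwarz gives
\[
1-T_j=1-\E W+\E[W(1-G)]\le2\gamma+\sqrt{4(1-T_{j-1})+(4h+8)\gamma}.
\]
After $h$ iterations we have a bound on $1-T_h$ that depends only on $h$ and $\gamma$ and tends to zero with $\gamma$.
\end{proof}

\subsection{Counting the Exceptions}

We now combine the two lemmas with transference. It matters here that one dense model matches the number of copies and all the box densities together.

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
The case $\rho=1$ is trivial, so let $\rho<1$. The ground set is the disjoint union of the sets $V_e$, and has size $n=hN^\ell$. Take $\gamma$ from Lemma~\ref{lem:dense} and put
\[
L:=\ln(1/\beta)+h\ell,\qquad\kappa:=\exp(1+3L/\gamma),\qquad p:=\min\{1,\kappa\rho\}.
\]
As $\beta\le1/2$, we have $\kappa\le\beta^{-A_0}$ for some $A_0=A_0(H,\delta)$.

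\emph{The instances.} Use two labels, so that assignments are subsets. Give weight $N^{-v}$ to the $h$-element edge set of each possible copy, and weight $N^{-\ell}$ to each singleton. Thus $r=h$. Let $\cG$ contain the instance that counts chosen copies with weight $N^{-v}$. For each box in each $V_e$, let it also contain the instance that counts the chosen elements of that box with weight $N^{-\ell}$.

Put $\tau:=2^\ell N^{-1/m_\ell(H)}$. For $A\ge\ell$ we have $\tau/p\le\tau/\rho\le2^\ell\beta^A\le1$. By~\eqref{eq:ma}, $\tau n\ge h2^\ell N^a$. Each $V_e$ has at most $\exp(2^\ell N^a)$ boxes, so~\eqref{eq:standing} holds.

For a nonempty $F\subseteq E(H)$, exactly $N^{2v-v(F)}$ ordered pairs of possible copies agree on all edges of $F$. The copies alone therefore give
\[
\Lambda(\tau)^2\le h\sum_{F\ne\emptyset}e(F)\,N^{\ell-v(F)}\tau^{1-e(F)}\le h^22^h,
\]
by the definition of $m_\ell(H)$. The singletons alone give $\Lambda=h$. By subadditivity, $\eta\le C_H\beta^{A/2}$ for a constant $C_H$. Choose $A=A(H,\delta)\ge\ell$ so large that, for all $\beta\le1/2$,
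\begin{equation}\label{eq:choice}
\beta^A+2\kappa\eta\le\gamma\kappa^{-2h},\qquad2\kappa^h\eta\le\delta/2.
\end{equation}

\emph{Covering an exception.} Suppose that there are more than $\beta^m\binom{N^\ell}m^h$ exceptional systems, and let $Y$ be a uniformly random one. A binomial variable with parameters $N^\ell$ and $\rho$ has mode $m$, so it equals $m$ with probability at least $1/(N^\ell+1)$. All exceptional systems are equally likely values of $S_\rho$. The relative entropy of $Y$ with respect to $S_\rho$ is thus
\[
-\ln\Prob(S_\rho\text{ is exceptional})\le m\ln(1/\beta)+h\ln(N^\ell+1)\le Lm,
\]
where we used $m\ge N$.

Couple $Y$ with $S=S_p$ by Lemma~\ref{lem:cover}, so that $\E|Y\setminus S|\le\gamma m/3$. By Markov's inequality and Theorem~\ref{thm:main}, the events $|Y\setminus S|>\gamma m$ and $X>2\eta$ have probabilities at most $1/3$ and $1/2$. Fix an outcome in which neither occurs.

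\emph{The dense model.} Since $X\le2\eta$, there is a system $Y^*$ whose profile is within $2\eta$ of the rescaled profile of $Y\cap S$. Put
\[
W_e:=\frac p\rho\,\one_{Y_e^*},\qquad U_e:=W_e+\frac1\rho\,\one_{Y_e\setminus S}.
\]
Then $0\le W_e\le\min\{\kappa,U_e\}$. The box instances give
\[
\cut{U_e-\one_{Y_e}/\rho}=\frac p\rho\,\cut{\one_{Y^*_e}-\one_{Y_e\cap S}/p}\le2\kappa\eta.
\]
By the regularity of $Y$ and~\eqref{eq:choice}, $\cut{U_e-1}\le\gamma\kappa^{-2h}$. Also $\E W_e\ge\E U_e-\gamma\ge1-2\gamma$. So Lemma~\ref{lem:dense} applies. Finally, the instance that counts copies gives
\[
\frac{\#\{\text{copies in }Y\cap S\}}{\rho^hN^v}\ge\E\prod_eW_e(x_e)-2\kappa^h\eta\ge1-\delta.
\]
This contradicts the assumption that $Y$ is exceptional.
\end{proof}

\section{Conclusion}

The value of optimizing in hindsight is controlled by the width of the gradients, and a second random sample bounds that width on any hypergraph. This puts the sampling of dense constraint satisfaction problems and transference in sparse random sets under one inequality. Three questions remain.

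\paragraph{The error on a given hypergraph.}
Proposition~\ref{prop:sharp} shows optimality over all $(K,\tau)$-bounded hypergraphs, and we make no such claim for any particular one. For a regular linear hypergraph whose sample has degree $\Delta$, our error is $O(\Delta^{-1/(2r-2)})$. What is the best exponent? Remark~\ref{rem:hadamard} is built from the Hadamard code, and suggests that the answer is tied to locally decodable codes.

\paragraph{Large alphabets.}
The factor $\sqrt k$ comes from vector contraction. Can it be replaced by a power of $\ln k$ on sparse hypergraphs while keeping the factor $\sqrt{\tau/p}$?

\paragraph{Upper tails.}
Theorem~\ref{thm:tail} relies on nonnegative costs. Upper tails can be caused by small dense structures that a second moment does not detect. Is there a comparable variational principle once these structures are removed?

\section*{AI Disclosure}
This paper was written by an AI system and has not been checked by a human referee. The two references marked $\dagger$ are quoted from memory and could not be consulted. Statements about priority reflect the literature known to the writer.

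\begin{thebibliography}{BCCFM26}
\small
\bibitem[ABLM]{ABLM} $\dagger$ P. Allen, J. B\"ottcher, J. Lada, and D. Mergoni Cecchelli. A transference principle and a counting lemma for sparse hypergraphs. In the PhD thesis of D. Mergoni Cecchelli, London School of Economics, 2025.
\bibitem[AFKK03]{AFKK03} N. Alon, W. Fernandez de la Vega, R. Kannan, and M. Karpinski. Random sampling and approximation of MAX-CSPs. \emph{J. Comput. System Sci.} 67, 2003.
\bibitem[ALWZ21]{ALWZ21} R. Alweiss, S. Lovett, K. Wu, and J. Zhang. Improved bounds for the sunflower lemma. \emph{Ann. of Math.} 194, 2021.
\bibitem[Aug21]{Aug21} F. Augeri. A transportation approach to the mean-field approximation. \emph{Probab. Theory Related Fields} 180, 2021.
\bibitem[BCCFM26]{BCCFM26} M. Bernasconi, M. Castiglioni, A. Celli, G. Farina, and G. Malavolta. A subsampling theorem for constraint satisfaction problems with large arity. arXiv:2608.00203, 2026.
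\bibitem[BG20]{BG20} J. Bri\"et and S. Gopi. Gaussian width bounds with applications to arithmetic progressions in random settings. \emph{Int. Math. Res. Not.}, 2020.
\bibitem[BLM13]{BLM13} S. Boucheron, G. Lugosi, and P. Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.
\bibitem[BMS15]{BMS15} J. Balogh, R. Morris, and W. Samotij. Independent sets in hypergraphs. \emph{J. Amer. Math. Soc.} 28, 2015.
\bibitem[BS20]{BS20} J. Balogh and W. Samotij. An efficient container lemma. \emph{Discrete Anal.}, 2020.
\bibitem[BW26]{BW26} X. Bei and W. Wu. The optimizer's windfall: Bounding hindsight gain under random restrictions. arXiv:2611.03468, 2026.
\bibitem[CD16]{CD16} S. Chatterjee and A. Dembo. Nonlinear large deviations. \emph{Adv. Math.} 299, 2016.
\bibitem[CG16]{CG16} D. Conlon and W. T. Gowers. Combinatorial theorems in sparse random sets. \emph{Ann. of Math.} 184, 2016.
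\bibitem[CGSS14]{CGSS14} D. Conlon, W. T. Gowers, W. Samotij, and M. Schacht. On the K\L R conjecture in random graphs. \emph{Israel J. Math.} 203, 2014.
\bibitem[Eld18]{Eld18} R. Eldan. Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations. \emph{Geom. Funct. Anal.} 28, 2018.
\bibitem[FKNP21]{FKNP21} K. Frankston, J. Kahn, B. Narayanan, and J. Park. Thresholds versus fractional expectation-thresholds. \emph{Ann. of Math.} 194, 2021.
\bibitem[FRS10]{FRS10} E. Friedgut, V. R\"odl, and M. Schacht. Ramsey properties of random discrete structures. \emph{Random Structures Algorithms} 37, 2010.
\bibitem[GMS07]{GMS07} S. Gerke, M. Marciniszyn, and A. Steger. A probabilistic counting lemma for complete graphs. \emph{Random Structures Algorithms} 31, 2007.
\bibitem[GS05]{GS05} S. Gerke and A. Steger. The sparse regularity lemma and its applications. In \emph{Surveys in Combinatorics 2005}. Cambridge University Press.
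\bibitem[K\L R97]{KLR97} Y. Kohayakawa, T. \L uczak, and V. R\"odl. On $K^4$-free subgraphs of random graphs. \emph{Combinatorica} 17, 1997.
\bibitem[KS23]{KS23} G. Kozma and W. Samotij. Lower tails via relative entropy. \emph{Ann. Probab.} 51, 2023.
\bibitem[KT00]{KT00} J. Katz and L. Trevisan. On the efficiency of local decoding procedures for error-correcting codes. In \emph{STOC}, 2000.
\bibitem[Mau16]{Mau16} A. Maurer. A vector-contraction inequality for Rademacher complexities. In \emph{ALT}, 2016.
\bibitem[RR95]{RR95} V. R\"odl and A. Ruci\'nski. Threshold functions for Ramsey properties. \emph{J. Amer. Math. Soc.} 8, 1995.
\bibitem[Sch16]{Sch16} M. Schacht. Extremal results for random discrete structures. \emph{Ann. of Math.} 184, 2016.
\bibitem[ST15]{ST15} D. Saxton and A. Thomason. Hypergraph containers. \emph{Invent. Math.} 201, 2015.
\bibitem[Vee26]{Vee26} $\dagger$ W. Veeranonchai. Sparse counting lemma for $K_4$. Preprint, 2026.
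\end{thebibliography}

\end{document}
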